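\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rt}{\mathbf{r}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\dup}{\operatorname{dup}}
\newcommand{\drop}{\operatorname{drop}}
\newcommand{\Dv}[2]{D(#1\,\|\,#2)}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ta}{\tilde{a}}

\begin{document}

\title{\bf Room for Every File:\\ Distributed Paging via Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
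We study distributed paging, where processors with bounded memories hold
copies of files and serve reads and writes online. Using Bregman projections,
we obtain a randomized $O(\log^2 n\log m)$-competitive algorithm for every
network with $n$ processors and total memory $m$. To our knowledge, earlier
polylogarithmic ratios required a uniform network, or more memory than the
adversary has, or that files are never replicated. On some networks every
algorithm has ratio $\Omega(\log^2 n)$, even when $m=n$.
\end{abstract}

\section{Introduction}

Distributed paging is a classical model for managing data in a network whose
nodes have limited memory. It joins two online problems: paging, which asks
what to evict from a full memory, and file allocation, which asks where to keep
the copies of a shared file. The network is a metric space $(V,d)$ on $n\ge2$
processors. Processor $v$ has room for $k_v\ge1$ files, and $m=\sum_v k_v$ is
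the total memory. There is a set $\F$ of $F\le m$ files, each of size $s\ge1$.
A \emph{configuration} $S$ gives each processor $v$ a set $S_v$ of at most $k_v$
files, so that every file has at least one \emph{holder}. Requests arrive
online. A \emph{read} of file $f$ at $v$ costs the distance from $v$ to the
nearest holder of $f$. A \emph{write} costs the weight of a minimum Steiner
tree on $v$ and all holders of $f$. Between requests the algorithm may copy a
file from a holder $v$ to any processor $v'$ at cost $s\cdot d(v,v')$, and it
may delete any copy but the last for free.\footnote{Capacities are checked
whenever a request is served, so files in transit take no space. Some such
convention is needed, since for $F=m$ files can only be exchanged. Our
algorithm serves each request before reacting to it; the adversary may
reconfigure first.} A randomized algorithm is $c$-competitive if on every fixed
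request sequence its expected cost is at most $c$ times the offline optimum,
plus a constant independent of the sequence.

Bartal, Fiat, and Rabani~\cite{BFR95} introduced the problem in 1992, under the
name \emph{constrained file allocation}. They showed that deterministic
algorithms have ratio $\Omega(m)$, and matched this bound on uniform networks.
Awerbuch, Bartal, and Fiat~\cite{ABF93} then showed that randomization brings
the ratio on uniform networks down to $\Theta(\log m)$. On general networks,
polylogarithmic ratios were obtained for two relaxed versions. Awerbuch, Bartal,
and Fiat~\cite{ABF98} allow the algorithm polylogarithmically more memory than
the adversary; their bounds depend on $n$ and on the diameter.
Bartal~\cite{Bar96} treats \emph{constrained file migration}, where each file
has a single copy. For read-only files on ultrametrics, Li et al.~\cite{LPTV06}
showed that a memory blowup linear in the depth of the hierarchy is necessary
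and sufficient for a constant ratio. These works leave open the question for the
original problem: \emph{is there a polylogarithmic ratio on every network, when
the algorithm and the adversary have the same memory?} We know of no such bound
even for ultrametrics.

Our main result answers this question.

\begin{theorem}[General Networks]\label{thm:main}
For every network, all capacities, and every file size, distributed paging has
a randomized $O(\log^2 n\log m)$-competitive algorithm.
\end{theorem}

One logarithm comes from embedding the network in a tree, and it disappears for
hierarchical networks.

\begin{theorem}[Ultrametrics]\label{thm:ultra}
If $(V,d)$ is an ultrametric, distributed paging has a randomized
$O(\log n\log m)$-competitive algorithm.
\end{theorem}

Distributed paging contains the $(n-1)$-server problem on the same metric, so
the lower bound of Bubeck, Coester, and Rabani~\cite{BCR23} carries over.

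\begin{proposition}[Lower Bound]\label{prop:lower}
There are $n$-point networks on which every randomized algorithm has ratio
$\Omega(\log^2 n)$, even with two files, unit capacities, and no writes.
\end{proposition}

Thus Theorem~\ref{thm:main} is within a factor $O(\log m)$ of the best possible
worst-case ratio. We do not close this gap. Our algorithm is centralized, and we
make no claim about its running time.

\medskip\textbf{Extra Memory.}
A little more memory removes the dependence on $m$.

\begin{theorem}\label{thm:extra}
Let $\eps\in(0,1]$. If the algorithm may keep $\lceil(1+\eps)k_v\rceil$ files at
each processor $v$, and the adversary only $k_v$, then the factor $\log m$ in
Theorems~\ref{thm:main} and~\ref{thm:ultra} can be replaced by
$\log\frac{2\log n}{\eps}$.
\end{theorem}

\medskip\textbf{Techniques.}
We build on the projection algorithm of Buchbinder, Gupta, Molinaro, and
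Naor~\cite{BGMN19} for $k$-server on trees. It keeps a point in the anti-server
polytope of Bubeck et al.~\cite{BCLLM18}. After each request, it replaces this
point by its Bregman projection, for a shifted entropy, onto the part of the
polytope that serves the request. The analysis charges the movement to Lagrange
multipliers, compares the multipliers across levels, and pays for them with the
reverse-Pythagorean inequality. This argument needs only two things from the
polytope. Each constraint should bound a sum of variables from below, by a
constant plus variables from earlier levels. Also, the variables should stay
at most $1$ without this being imposed. Our task is to put distributed paging
into such a form.

The obstacle is that evictions cascade. The last copy of a file cannot be
dropped, so it must be sent elsewhere, where it displaces another file. On a
tree, the obvious relaxation says that a file present in a subtree is present in
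one of its child subtrees. In terms of variables that measure absence, this is
an upper bound on the children, which is the wrong direction. We remove this
constraint altogether. Our relaxation, called a \emph{plan}, has a wish list of
files for each subtree and a number, the \emph{surplus} of the subtree, which
counts its slots that are empty or spent on duplicates. Wish lists at different
heights need not agree; they interact only through the surpluses. The surpluses
behave like servers, and the resulting polytope has the required form.

It remains to show that so weak a relaxation can be realized. We round the plan
from the root down. We then fill the memories, again from the root down, placing
the files that no child wishes for into whatever room is left. A change at a
node causes only a constant number of changes among its children, and these are
cheap because edge lengths decrease geometrically.

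\paragraph{Roadmap.}
In \S\ref{sec:layered} we analyze projections for an abstract covering problem.
In \S\ref{sec:hst} we use this to maintain fractional plans on trees, and in
\S\ref{sec:round} we turn them into configurations. General networks and file
sizes are handled in \S\ref{sec:general}. Some supporting proofs are in
Appendix~\ref{app:omitted}, and Proposition~\ref{prop:lower} is proved in
Appendix~\ref{app:lower}.

\subsection{Related Work}

Without capacities the files are independent, and the problem is file
allocation~\cite{BFR95}. Static placement in hierarchical caches was studied by
Korupolu, Plaxton, and Rajaraman~\cite{KPR01}. Our constraint on duplicates at a
single node resembles companion caching~\cite{MS04}, with a companion whose size
changes over time.

Polylogarithmic ratios for $k$-server were obtained in
\cite{BBMN15,BCLLM18,BGMN19}. Recent preprints give an $O(\log^2k)$ randomized
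ratio on all metrics~\cite{Ope26} and prove the deterministic $k$-server
conjecture~\cite{CKZ26}. We do not use these two results, and we know of no
reduction from distributed paging to $k$-server. Bhattacharya et
al.~\cite{BBLS23} use entropic projections to chase packing and covering
constraints. Their constraints have non-negative coefficients and may be
violated slightly, while ours have both signs and must be met exactly in the end.

Section~\ref{sec:layered} is an abstraction of the proof in~\cite{BGMN19}. The
unary encoding of the surpluses and the function $\sigma$ in
Appendix~\ref{app:omitted} come from~\cite{BCLLM18}. Our exchange argument for
rounding and our use of heavy paths follow ideas in~\cite{BBMN15}. Sampling
requests to handle the file size is standard~\cite{Wes94,BCI01}. The new
ingredients are the plans, the polytope that encodes them, and their conversion
into configurations.

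\subsection{Notation and Preliminaries}

We write $t^+=\max(t,0)$ and $a(Q)=\sum_{e\in Q}a_e$. The symbol $\Delta$ denotes
the change in one time step; for a set $X$, the number of elements that enter
or leave is $|\Delta X|$. An \emph{additive constant} may depend on everything
except the request sequence.

Given weights $w_e>0$ and a shift $\delta>0$, let $\norm{a}_w=\sum_ew_e|a_e|$ and
$\ta_e=a_e+\delta$. The Bregman divergence of the shifted entropy is
\[
  \Dv{b}{a}=\sum_e w_e\Big(\tilde b_e\ln\frac{\tilde b_e}{\ta_e}-\tilde b_e+\ta_e\Big).
\]
It is non-negative on non-negative vectors, because
\begin{equation}\label{eq:log}
  p-q\le p\ln(p/q)\qquad\text{for all }p,q>0.
\end{equation}
Expanding the definition gives the identity behind the reverse-Pythagorean
inequality:
\begin{equation}\label{eq:three}
  \Dv{y}{a}-\Dv{y}{b}=\Dv{b}{a}+\sum_e(y_e-b_e)\,w_e\ln\frac{\tilde b_e}{\ta_e}.
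\end{equation}

An \emph{HST} is a tree $T$ with root $\rt$ and leaf set $V$, with all leaves at
the same depth. The edge from a node $u$ to its parent $p(u)$ has length $w_u$.
This length depends only on the depth of $u$, and shrinks by a factor of $10$
with each step down. Nodes may have a single child. We write $\ch(u)$ for the
children of $u$, $L_u$ for the leaves below $u$, and $d_T$ for the tree metric.
Every ultrametric $d$ has an HST with $d\le d_T\le O(1)\,d$. For general metrics
we use the following theorem; changing the separation to $10$ costs only a
constant factor.

\begin{theorem}[\cite{FRT04}]\label{thm:frt}
For every $n$-point metric $(V,d)$ there is a finitely supported distribution
over HSTs such that $d\le d_T$ always, and
$\E\,d_T(v,v')\le O(\log n)\,d(v,v')$ for all $v,v'\in V$.
\end{theorem}

\section{The Layered Covering Problem}\label{sec:layered}

We begin with the projection argument, in a setting that does not mention files.
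There is a finite set $E$ of \emph{atoms}. Each atom has a weight $w_e>0$ and a
level $\lev(e)\in\{1,\dots,\ell\}$. A constraint on $a\in\R^E$ is \emph{layered}
if it has the form
\[
  a(Q)\ge b+a(P),
\]
where $b\ge0$, $|Q|\ge|P|$, and every atom of $P$ has a smaller level than every
atom of $Q$. At time $t$ we are given a finite family of layered constraints,
which includes $a_e\ge0$ for all $e$, and a set $R_t\subseteq E$ of requested
atoms. The adversary picks a vector $y^t\in\{0,1\}^E$ that satisfies these
constraints and vanishes on $R_t$. The algorithm must satisfy the same
constraints, but only needs $a_e\le\delta$ on $R_t$. Both start at $a^0=y^0$ and
pay for their movement in $\norm{\cdot}_w$.

\subsection{The Projection Algorithm}

Let $K_t$ be the polyhedron of points allowed to the algorithm at time $t$. Set
\[
  a^t:=\arg\min_{a\in K_t}\Dv{a}{a^{t-1}}.
\]
The minimizer exists and is unique, since $y^t\in K_t$ and the objective is
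strictly convex and coercive.

Fix $t$, and index the layered constraints by $i$. The constraints are linear
and the objective is differentiable on $K_t$, so the KKT conditions hold. They
give multipliers $\lambda_i\ge0$ and $\gamma_e\ge0$ such that
\begin{equation}\label{eq:kkt}
  w_e\ln\frac{\ta^t_e}{\ta^{t-1}_e}=\alpha_e-\beta_e-\gamma_e,\qquad
  \alpha_e:=\sum_{i:\,e\in Q_i}\lambda_i,\qquad
  \beta_e:=\sum_{i:\,e\in P_i}\lambda_i.
\end{equation}
If $\gamma_e>0$, then $e\in R_t$ and $a^t_e=\delta$. If $\lambda_i>0$, then
constraint $i$ is tight, which in shifted variables reads
\begin{equation}\label{eq:cs}
  \ta^t(Q_i)-\ta^t(P_i)=\hat b_i,\qquad\text{where }
  \hat b_i:=b_i+\delta(|Q_i|-|P_i|)\ge0.
\end{equation}
Let $A_e:=\ta^t_e\alpha_e$ and $B_e:=\ta^t_e\beta_e$. By \eqref{eq:log}
and~\eqref{eq:kkt},
\begin{equation}\label{eq:local}
  w_e\,\Delta a_e\le A_e-B_e,\qquad\text{and hence}\qquad
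  w_e(\Delta a_e)^+\le A_e.
\end{equation}

\subsection{Analysis}

Assume that $a^t\le1$ coordinatewise at all times; we will verify this in our
application. The potential is $\Dv{y^t}{a^t}$.

\paragraph{When OPT moves:}
For $y,a\in[0,1]^E$, the derivative of $\Dv{y}{a}$ in $y_e$ is
$w_e\ln(\tilde y_e/\ta_e)$, whose absolute value is at most
$w_e\ln(1+1/\delta)$. Therefore
\begin{equation}\label{eq:opt}
  \Dv{y^t}{a^{t-1}}-\Dv{y^{t-1}}{a^{t-1}}\le\ln(1+1/\delta)\,\norm{\Delta y}_w.
\end{equation}

\paragraph{When ALG moves:}
Let $\drop_t:=\Dv{y^t}{a^{t-1}}-\Dv{y^t}{a^t}$. Substitute \eqref{eq:kkt} into
\eqref{eq:three} and use complementary slackness:
\begin{align}
  \drop_t&=\Dv{a^t}{a^{t-1}}+\sum_i\lambda_i\big(y^t(Q_i)-y^t(P_i)-b_i\big)
      +\sum_e\gamma_e(a^t_e-y^t_e)\notag\\
    &\ge\Dv{a^t}{a^{t-1}}+\delta\sum_e\gamma_e.\label{eq:pyth}
\end{align}
Adapting a term of~\cite{BGMN19}, we call $\Theta_t:=\sum_i\lambda_i\hat b_i$ the
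\emph{shadow cost}. By \eqref{eq:cs}, it equals $\sum_e(A_e-B_e)$. Now multiply
\eqref{eq:kkt} by $\ta^t_e$ and sum over $e$. Since $\ta^t_e=2\delta$ whenever
$\gamma_e>0$, we get
\begin{equation}\label{eq:shadow}
  \Theta_t=\Dv{a^t}{a^{t-1}}+\sum_ew_e\Delta a_e+2\delta\sum_e\gamma_e
  \;\stackrel{\eqref{eq:pyth}}{\le}\;2\drop_t+\sum_ew_e\Delta a_e.
\end{equation}

\subsection{Bounding the Movement by the Shadow Cost}

\begin{lemma}[One Level]\label{lem:level}
For every level $h$,
\[
  \sum_{e:\,\lev(e)=h}A_e\le\Theta_t-\sum_{e:\,\lev(e)<h}w_e\Delta a_e.
\]
\end{lemma}

\begin{proof}
Let $E_h$ be the set of atoms of level at most $h$. Then
\[
  \sum_{e\in E_h}A_e-\sum_{e\in E_{h-1}}B_e
  =\sum_i\lambda_i\big[\ta^t(Q_i\cap E_h)-\ta^t(P_i\cap E_{h-1})\big].
\]
Consider a constraint with $\lambda_i>0$. If $Q_i$ meets $E_h$, then
$P_i\subseteq E_{h-1}$, and the bracket is at most $\hat b_i$ by \eqref{eq:cs}.
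Otherwise the bracket is at most $0\le\hat b_i$. So the right side is at most
$\Theta_t$. It remains to apply \eqref{eq:local} to the atoms of $E_{h-1}$.
\end{proof}

Sum Lemma~\ref{lem:level} over the $\ell$ levels, and use \eqref{eq:local} and
\eqref{eq:shadow}. This gives
\[
  \sum_ew_e(\Delta a_e)^+\le2\ell\,\drop_t+\sum_e\lev(e)\,w_e\Delta a_e.
\]
Over time, the last term telescopes to at most $\ell\,w(E)$. The potential
starts at zero and is never negative, so \eqref{eq:opt} gives
$\sum_t\drop_t\le\ln(1+1/\delta)\sum_t\norm{\Delta y}_w$. Finally, the total
decrease of a coordinate exceeds its total increase by at most $1$. We have
proved the following.

\begin{theorem}[Layered Covering]\label{thm:layered}
If the projections satisfy $a^t\le1$ for all $t$, then
\[
  \sum_t\norm{a^t-a^{t-1}}_w\le
  4\ell\ln(1+1/\delta)\sum_t\norm{y^t-y^{t-1}}_w+(2\ell+1)\,w(E).
\]
\end{theorem}

\section{The Distributed Paging Problem on HSTs}\label{sec:hst}

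Fix an HST $T$. For a node $u$ and a configuration $S$, let
$k_u:=\sum_{v\in L_u}k_v$ and $S_u:=\bigcup_{v\in L_u}S_v$. We measure the
distance between configurations by
\[
  \norm{S-S'}:=\sum_{u\ne\rt}w_u\,|S_u\mathbin{\triangle}S'_u|.
\]
Up to constant factors and an additive constant, the total distance traveled
equals the total length of the copy operations (Lemma~\ref{lem:copy}).

A configuration \emph{satisfies} a read of $f$ at $v$ if $f\in S_v$. It
satisfies a write of $f$ at $v$ if $v$ is the only holder of $f$. In the
\emph{strict} problem, the algorithm must respond to each request by moving to a
configuration that satisfies it. We reduce distributed paging to the strict
problem in \S\ref{sec:general}.

\begin{theorem}[Main Theorem: Strict Problem]\label{thm:strict}
There is a randomized online algorithm for the strict problem whose
configurations $S^t$ obey
\[
  \E\sum_t\norm{S^t-S^{t-1}}\le O(\log n\log m)\sum_t\norm{O^t-O^{t-1}}+C
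\]
for every sequence of configurations $O^t$ that starts at the initial
configuration and satisfies the requests. Here $C$ is an additive constant. If
the algorithm has capacities $\lceil(1+\eps)k_v\rceil$, then $\log m$ can be
replaced by $\log\frac{2\log n}{\eps}$.
\end{theorem}

\subsection{Translating between Configurations and Plans}

Given numbers $x_{u,f}\in[0,1]$ for all nodes $u$ and files $f$, define
\[
  |x_u|:=\sum_fx_{u,f},\qquad
  \dup_u(x):=\sum_f\Big(\sum_{c\in\ch(u)}x_{c,f}-1\Big)^+.
\]
A \emph{plan} consists of such numbers together with \emph{surpluses} $z_u\ge0$,
where $x_{\rt,f}=1$ for all $f$, $z_\rt=k_\rt-F$, and
\begin{align}
  z_u+|x_u|&\le k_u&&\text{for every node }u,\tag{P1}\label{eq:p1}\\
  \dup_u(x)+\sum_{c\in\ch(u)}z_c&\le z_u&&\text{for every internal node }u.
  \tag{P2}\label{eq:p2}
\end{align}
A configuration $S$ gives a plan in which both constraints are equalities: let
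$x_{u,f}$ indicate whether $f\in S_u$, and let $z_u=k_u-|S_u|$. In a general
plan, however, $x_{u,f}$ may be larger or smaller than the values $x_{c,f}$ at
the children.

A plan \emph{$\delta$-satisfies} a read of $f$ at $v$ if $x_{u,f}\ge1-\delta$ for
all $u$ on the path from $\rt$ to $v$. For a write we also require $x_{u,f}=0$
for all $u$ off this path. When $\delta=0$ we say that the plan \emph{satisfies}
the request. The movement of a plan is measured by
\[
  \norm{\Delta(x,z)}:=\sum_{u\ne\rt}w_u\Big(|\Delta z_u|+\sum_f|\Delta x_{u,f}|\Big).
\]
The next two lemmas, proved in \S\ref{sec:round} for arbitrary integer
capacities, show that plans are all we need.

\begin{lemma}[Integral Plans]\label{lem:integral}
A sequence of plans that is fixed in advance and revealed online can be rounded
online to random integral plans, with the expected movement of each step growing
by a constant factor. Entries $x_{u,f}$ that equal $0$ or $1$ are preserved.
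\end{lemma}

\begin{lemma}[Realizing Plans]\label{lem:realize}
A sequence of integral plans can be converted online into configurations, with
the total movement growing by a constant factor and an additive constant. If a
plan satisfies a request, so does the corresponding configuration.
\end{lemma}

\subsection{Atoms and the Polytope}

At each internal node, call one child with the most leaves \emph{heavy}, and the
other children \emph{light}. The root is neither. A root--leaf path contains at
most $\log_2n$ light nodes. Set $\ell:=\lfloor\log_2n\rfloor+1$. There are two
kinds of atoms, and an atom of node $u$ has weight $w_u$.
\begin{itemize}
\item A \emph{file atom} $(u,f)$ for each $u\ne\rt$ and $f\in\F$. It has level
  $\ell$, and $a_{u,f}=1$ means that $f$ is absent below $u$.
\item A \emph{surplus atom} $(u,j)$ for each light node $u$ and $1\le j\le k_u$.
  Its level is the number of light nodes on the path from $\rt$ to $u$, including
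  $u$, and $a_{u,j}=1$ means that the surplus of $u$ is less than $j$.
\end{itemize}
We also use the constants $a_{\rt,f}:=0$, and $a_{u,j}:=1$ for $j>k_u$. A
configuration $S$ is encoded by the vector $y(S)\in\{0,1\}^E$ with
$y_{u,f}=1$ iff $f\notin S_u$, and $y_{u,j}=1$ iff $j>k_u-|S_u|$.

The \emph{spine} of a node $u$ is the path that starts at $u$ and follows heavy
children down to a leaf. Let $\chi_u$ be the set of all atoms that belong to
children of nodes on the spine of $u$. For an internal node $u'$ on the spine and
a file $f$, call $\{(c,f):c\in\ch(u')\}$ a \emph{group}. The groups partition the
file atoms of $\chi_u$. For $U\subseteq\chi_u$, let
\[
  \rho(U):=|U|-(\text{number of groups that meet }U).
\]
If all atoms of $U$ were $0$, they would use up $\rho(U)$ units of surplus,
because the first copy in each group is free. The polyhedron $K$ consists of the
vectors $a\ge0$ that satisfy
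\begin{align}
  a(U)&\ge\sum_{j=1}^{\rho(U)}a_{u,j}
    &&\text{for light }u\text{ and }U\subseteq\chi_u,\tag{K1}\label{eq:k1}\\
  a(U)+\sum_{f\in G}a_{u,f}&\ge\rho(U)+|G|-k_u
    &&\text{for all }u,\ U\subseteq\chi_u,\ G\subseteq\F.\tag{K2}\label{eq:k2}
\end{align}
Constraints \eqref{eq:k2} with a non-positive right side follow from $a\ge0$, so
we do not list them. The others are layered, with $P=\emptyset$. Constraint
\eqref{eq:k1} is layered too. Its constant is $(\rho(U)-k_u)^+$, it has at most
$\rho(U)\le|U|$ variables on the right, and all atoms of $\chi_u$ have a larger
level than the surplus atoms of $u$.

To interpret these constraints, take $a\in[0,1]^E$. Put $x_{u,f}:=1-a_{u,f}$, and
for light $u$ put $\zeta_u:=\sum_{j\le k_u}(1-a_{u,j})$. Define the \emph{load}
$\Lambda_u$ to be $0$ at a leaf, and at a node $u$ with heavy child $h$ let
\begin{equation}\label{eq:load}
  \Lambda_u:=\dup_u(x)+\sum_{c\in\ch(u)\setminus\{h\}}\zeta_c+\Lambda_h.
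\end{equation}
Then
\begin{equation}\label{eq:max}
  \Lambda_u=\max_{U\subseteq\chi_u}\big(\rho(U)-a(U)\big).
\end{equation}
Indeed, $\rho(U)-a(U)$ is $\sum_{e\in U}(1-a_e)$ minus the number of groups met.
To maximize it, one takes all surplus atoms, and from each group either
everything or nothing.

\begin{lemma}[Encoding]\label{lem:encode}
For all configurations $S,S'$, we have $y(S)\in K$ and
$\norm{y(S)-y(S')}_w\le2\norm{S-S'}$.
\end{lemma}

\begin{proof}
Let $y=y(S)$ and $z_u=k_u-|S_u|$. For the vector $y$ we have $\zeta_c=z_c$ at
light nodes. Comparing \eqref{eq:load} with \eqref{eq:p2} gives $\Lambda_u\le z_u$
by induction from the leaves. So by \eqref{eq:max},
$y(U)\ge(\rho(U)-z_u)^+$. For light $u$, this lower bound is exactly the right
side of \eqref{eq:k1}. Adding $\sum_{f\in G}y_{u,f}\ge|G|-|S_u|$ to
$y(U)\ge\rho(U)-z_u$ gives \eqref{eq:k2}. Finally, at most
$|S_u\mathbin{\triangle}S'_u|$ atoms of each kind change at node $u$.
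\end{proof}

\subsection{The Projection Algorithm}

Let $\delta:=\eps/(4\ell)$, where we take $\eps:=1/(2m)$ if the algorithm has no
extra memory. The polyhedron $K$ is always defined with the adversary's
capacities. Start with the encoding $a^0$ of the initial configuration.

Suppose request $t$ is for file $f$ at $v$. Let $R_t$ be the set of atoms $(u,f)$
with $u\ne\rt$ on the path from $\rt$ to $v$. Let $K_t$ be the set of $a\in K$
with $a_e\le\delta$ on $R_t$. For a write, add the layered constraints
$a_{u,f}\ge1$ for all $u$ off the path. Then $a^t$ is the projection of $a^{t-1}$
onto $K_t$. By Lemma~\ref{lem:encode}, this is an instance of the problem in
\S\ref{sec:layered}, and $y^t=y(O^t)$ is a legal choice for the adversary.

\subsection{Properties of the Projected Point}\label{sec:props}

Three more facts lead from the projections to plans. Their proofs are in
Appendix~\ref{app:props}.

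\begin{claim}[Box]\label{clm:box}
For all $t$, we have $a^t\le1$.
\end{claim}

The vector $a^t$ records surpluses only at light nodes, which is what keeps the
number of levels logarithmic. The other surpluses can be filled in.

\begin{lemma}[Filling In]\label{lem:fill}
There is an $O(1)$-Lipschitz map from $K\cap[0,1]^E$, with the norm
$\norm{\cdot}_w$, to plans, such that $x_{u,f}=1-a_{u,f}$.
\end{lemma}

The plan obtained from $a^t$ only $\delta$-satisfies request $t$. The last lemma
repairs this.

\begin{lemma}[Removing the Shift]\label{lem:repair}
Let $\eps\in(0,1]$ and $\delta=\eps/(4\ell)$. There is an $O(1)$-Lipschitz map
from plans to plans for the capacities $\lceil(1+\eps)k_v\rceil$, such that the
image satisfies every request that the original $\delta$-satisfies. If
$\eps=1/(2m)$, there is such a map into plans for the original capacities.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
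Claim~\ref{clm:box} lets us apply Theorem~\ref{thm:layered}. Together with
Lemma~\ref{lem:encode}, it bounds the total movement of $a^t$ by
\[
  8\ell\ln(1+4\ell/\eps)\sum_t\norm{O^t-O^{t-1}}
\]
plus an additive constant. Now apply Lemmas~\ref{lem:fill}, \ref{lem:repair},
\ref{lem:integral}, and~\ref{lem:realize}, in this order. Each loses a constant
factor, and the resulting configurations satisfy the requests. Moving to the
first of these configurations costs an additive constant. For $\eps=1/(2m)$ we
have $\ln(1+4\ell/\eps)=O(\log m)$, since $n\le m$.
\end{proof}

\section{From Plans to Configurations}\label{sec:round}

We now prove Lemmas~\ref{lem:integral} and~\ref{lem:realize}. In both proofs each
node passes its decisions to its children. The changes may multiply by a factor
of at most $5$ per step down, while the edge lengths shrink by a factor of $10$.

\subsection{Proof of Lemma~\ref{lem:integral}}

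A \emph{rounding} of a real number $t$ is a random variable with values in
$\{\lfloor t\rfloor,\lceil t\rceil\}$ and mean $t$. It has the same law as
$\lfloor t+\xi\rfloor$, where $\xi$ is uniform in $[0,1)$.

\begin{lemma}[Splitting]\label{lem:split}
Let $q^t\in\R^I_{\ge0}$ and $N^t\ge\sum_iq^t_i$ be a fixed sequence, revealed
online. Suppose an online procedure, with finitely many outcomes of known
probabilities at each step, produces roundings $\hat N^t$ of $N^t$. Then we can
produce roundings $\hat q^t_i$ of $q^t_i$ online, with
$\sum_i\hat q^t_i\le\hat N^t$ always, and
\[
  \E\norm{\Delta\hat q}_1\le6\norm{\Delta q}_1+5\,\E|\Delta\hat N|.
\]
\end{lemma}

\begin{proof}
Add a coordinate with value $N^t-\sum_iq^t_i$. Since
$|\Delta N|\le\E|\Delta\hat N|$, the movement of the extended vector is at most
$2\norm{\Delta q}_1+\E|\Delta\hat N|$. So it suffices to treat the case
$\sum_iq^t_i=N^t$, maintain $\sum_i\hat q^t_i=\hat N^t$, and prove the bound
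$3\norm{\Delta q}_1+2\,\E|\Delta\hat N|$. We may start from the zero vector.

The joint law of $(\hat q^{t-1},\hat N^t)$ is known. Consider all its extensions
to a law of $(\hat q^{t-1},\hat N^t,\hat q^t)$ in which every $\hat q^t_i$ is a
rounding of $q^t_i$. These form a polytope. Choose one that minimizes
\[
  J:=\E\norm{\Delta\hat q}_1+2\,\E\Big|\sum_i\hat q^t_i-\hat N^t\Big|,
\]
and draw $\hat q^t$ from it conditionally on $(\hat q^{t-1},\hat N^t)$, with fresh
randomness.

One candidate is as follows. For each $i$, draw $\xi_i$ uniformly from the values
in $[0,1)$ with $\lfloor q^{t-1}_i+\xi_i\rfloor=\hat q^{t-1}_i$, and set
$\hat q^t_i=\lfloor q^t_i+\xi_i\rfloor$. Then $\xi_i$ is uniform in $[0,1)$, and
monotonicity gives $\E|\Delta\hat q_i|=|\Delta q_i|$. As
$\sum_i\hat q^{t-1}_i=\hat N^{t-1}$, this candidate has
$J\le3\norm{\Delta q}_1+2\,\E|\Delta\hat N|$.

It remains to show that $\sum_i\hat q^t_i=\hat N^t$ almost surely at the
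minimizer. The two sides have the same mean. If they can differ, then there are
outcomes $\omega^+$ and $\omega^-$ of positive probability in which the sum is
too large and too small, respectively. Any two values of $\hat N^t$ differ by at
most $1$, so
\[
  \sum_i\hat q^t_i(\omega^+)\ge\hat N^t(\omega^+)+1\ge\hat N^t(\omega^-)
  >\sum_i\hat q^t_i(\omega^-).
\]
Hence $\hat q^t_i(\omega^+)=\hat q^t_i(\omega^-)+1$ for some $i$. Exchange these
two values on a small probability mass $\mu$ of each outcome. The new law is
still in the polytope. The first term of $J$ grows by at most $2\mu$, and the
second falls by $4\mu$. This contradicts minimality.
\end{proof}

Given a plan, let $\pi_{u,f}:=(\sum_{c\in\ch(u)}x_{c,f}-1)^+$. Starting from the
fixed integer $\hat z_\rt=z_\rt$, we apply Lemma~\ref{lem:split} in three ways,
from the root down.
\begin{enumerate}
\item At each internal node $u$, split $\hat z_u$ into roundings $\hat z_c$ of the
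  $z_c$ for $c\in\ch(u)$, and $\hat\pi_{u,f}$ of the $\pi_{u,f}$. This is
  possible by \eqref{eq:p2}.
\item For each internal node $u$ and file $f$, split $1+\hat\pi_{u,f}$ into
  roundings $x'_{c,f}$ of the $x_{c,f}$ for $c\in\ch(u)$.
\item At each node $u\ne\rt$, split $k_u-\hat z_u$ into roundings $x''_{u,f}$ of
  the $x_{u,f}$. This is possible by \eqref{eq:p1}.
\end{enumerate}
Set $\hat x_{u,f}:=\min(x'_{u,f},x''_{u,f})$ for $u\ne\rt$, and
$\hat x_{\rt,f}:=1$. Then $(\hat x,\hat z)$ satisfies \eqref{eq:p2} by the first
two splits, and \eqref{eq:p1} by the third. A rounding of an integer is that
integer, so the entries $0$ and $1$ are preserved.

Fix a time step, and let $M:=\norm{\Delta(x,z)}$. Let $M_z$ and $M_\pi$ be the
expected weighted movements of $\hat z$ and $\hat\pi$, where $\hat\pi_{u,f}$ has
the weight of the children of $u$. We have
$|\Delta\pi_{u,f}|\le\sum_c|\Delta x_{c,f}|$ and $\Delta\hat z_\rt=0$. So weighting
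and summing the bounds for the first split gives
\[
  M_z+M_\pi\le6M+\tfrac5{10}M_z.
\]
Thus $M_z\le12M$ and $M_\pi\le6M$. The expected weighted movements of $x'$ and
$x''$ are at most $6M+5M_\pi$ and $6M+5M_z$. The movement of $\hat x$ is at most
their sum, which is $O(M)$. \qed

\subsection{Proof of Lemma~\ref{lem:realize}}

Given an integral plan, let $X_u:=\{f:x_{u,f}=1\}$ be the \emph{wish list} of $u$,
and let $N_u:=k_u-z_u$ be its \emph{quota}. Since $k_u=\sum_ck_c$, the plan
constraints say that
\begin{equation}\label{eq:quota}
  |X_u|\le N_u\le k_u,\qquad\sum_{c\in\ch(u)}N_c\ge N_u+\dup_u(x),\qquad N_\rt=F.
\end{equation}
We first reserve room for files, and then decide which reservations to fill.

\paragraph{Reservations.}
We maintain sets $Y_u\subseteq\F$ with $Y_\rt=\F$, $|Y_u|\le N_u$, and
$Y_u\subseteq\bigcup_{c\in\ch(u)}Y_c$. Suppose $Y_u$ has been determined for an
internal node $u$. For each file $f$, let $C_f:=\{c\in\ch(u):f\in X_c\}$. If $C_f$
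is nonempty, it has a designated \emph{primary} child, which we change only when
it leaves $C_f$. Let
\[
  Z_c:=\{f\in X_c: f\in Y_u,\text{ or }c\text{ is not the primary child of }f\}.
\]
The files of $\Gamma:=Y_u\setminus\bigcup_cX_c$ are the \emph{guests}. Each guest
is assigned to one child, with at most $N_c-|Z_c|$ guests at child $c$. The set
$Y_c$ consists of $Z_c$ and the guests at $c$.

Such an assignment exists. Each number $N_c-|Z_c|$ is non-negative, since
$Z_c\subseteq X_c$. Moreover, $\sum_c|Z_c|=\dup_u(x)+|Y_u|-|\Gamma|$, so
\eqref{eq:quota} gives
\[
  \sum_c(N_c-|Z_c|)\ge N_u-|Y_u|+|\Gamma|\ge|\Gamma|.
\]
When the plan changes, we first remove the files that are no longer guests. We
then evict as few guests as possible from the overfull children, and place the
evicted and the new guests wherever there is room.

\begin{claim}\label{clm:reserve}
In each step, $\sum_{u\ne\rt}w_u|\Delta Y_u|\le17\norm{\Delta(x,z)}$.
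\end{claim}

\begin{proof}
Fix an internal node $u$, and let $i:=|\Delta Y_u|$, $j:=\sum_c|\Delta X_c|$, and
$q:=\sum_c|\Delta N_c|$. The set $\{c:f\in Z_c\}$ is $C_f$ with at most one child
omitted. If $C_f$ changes, the omission accounts for at most two further changes.
If $C_f$ does not change, there is at most one change, and only if $f$ enters or
leaves $Y_u$. Hence $\sum_c|\Delta Z_c|\le i+3j$. Also $|\Delta\Gamma|\le i+j$.
The number of evicted guests is at most $q+\sum_c|\Delta Z_c|$, and each causes
two changes. Altogether,
\[
  \sum_c|\Delta Y_c|\le(i+3j)+(i+j)+2(q+i+3j)=4i+10j+2q.
\]
Multiply by the weight of the children and sum over $u$. Since $Y_\rt$ is fixed,
the left side $M_Y$ of the claim satisfies
$M_Y\le\frac4{10}M_Y+10\norm{\Delta(x,z)}$.
\end{proof}

\paragraph{Filling the reservations.}
A file may be reserved at a child although it is not reserved at the parent.
Fetching it could then be expensive, so we wait. Let $H^t_\rt:=\F$, and for
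$u\ne\rt$ define, from the root down,
\[
  H^t_u:=Y^t_u\cap\big(H^t_{p(u)}\cup H^{t-1}_u\big),\qquad H^{-1}_u:=\emptyset.
\]
In words, a reservation is filled once the parent's reservation is filled, and it
stays filled until it is canceled. If $u$ is internal and $f\in H^t_u$, then
$f\in Y^t_c$ for some child $c$, and so $f\in H^t_c$. Therefore the sets
$S^t_v:=H^t_v$ at the leaves contain every file. They respect the capacities,
since $|H^t_v|\le N_v\le k_v$.

Suppose the plan satisfies a request for $f$ at $v$. Then $f$ is on every wish
list along the path to $v$. By induction from the root, $f$ lies in $Y_u$ and in
$H_u$ along this path, so $f\in S_v$. For a write, $f$ is on no wish list off the
path. It is not a guest at any internal node of the path, because the next node
on the path wishes for it. By induction from the root, $f\notin Y_u$ for all $u$
off the path. So $v$ is the only holder.

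A file leaves $H_u$ only when it leaves $Y_u$. So the number of times files enter
$H_u$ is at most $F+\sum_t|\Delta Y_u|$. A file enters $H_u$ at time $t$ only if
it lies in $H^t_{p(u)}$. Hence Lemma~\ref{lem:copy}(a) applies, and the
configurations $S^t$ are produced by copy operations of total length at most
$3\sum_t\sum_{u\ne\rt}w_u|\Delta Y_u|$ plus an additive constant.
Claim~\ref{clm:reserve} and Lemma~\ref{lem:copy}(b) complete the proof. \qed

\section{An $O(\log^2n\log m)$ Bound for General Networks}\label{sec:general}

Choose an HST $T$ with $d\le d_T$ and $\E\,d_T\le\kappa\,d$. We can take
$\kappa=O(\log n)$ by Theorem~\ref{thm:frt}, and $\kappa=O(1)$ for an ultrametric.
The algorithm serves each request in its current configuration. Then, with
probability $1/s$ and independently of everything else, it passes the request to
the algorithm of Theorem~\ref{thm:strict} and follows the resulting move.

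To serve a request in a configuration $S$, one pays for a connected graph $W$ on a
subset of $V$. For a read, $W$ joins $v$ to one holder, and for a write, it joins
$v$ to all holders. Let $d_T(W)$ be the total $d_T$-length of its edges.

\begin{lemma}[Remote Service]\label{lem:remote}
Fix a configuration $S$ and a request for $f$ at $v$.
\begin{enumerate}
\item[(a)] If $S'$ satisfies the request, then serving it in $S$ costs at most
  $3\norm{S-S'}$.
\item[(b)] If $W$ serves the request in $S$, then some configuration $S'$, with
  the same capacities, satisfies the request and has $\norm{S-S'}\le2d_T(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use Lemma~\ref{lem:copy}(a) and $d\le d_T$. For a read, the copy operations
that turn $S$ into $S'$ connect $v$ to a holder of $f$ in $S$. For a write, those
that turn $S'$ into $S$ connect $v$ to all holders of $f$ in $S$.

(b) If $v$ does not hold $f$, move $f$ to $v$ from a holder $v'$ in $W$. If $v$ was
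full, move one of its other files to $v'$ in exchange, or just delete that file
from $v$ if $v'$ already holds it. For a write, also delete all other copies of
$f$. The set $S_u$ changes in at most two files, and it changes only if $L_u$
contains some but not all vertices of $W$. The total weight of these nodes $u$ is
at most $d_T(W)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:ultra}, and~\ref{thm:extra}]
Let $M$ be the total movement of the strict algorithm on the sampled requests. By
Lemma~\ref{lem:copy}(a), our reconfiguration cost is at most $3sM$. Let $S$ be our
configuration when request $t$ arrives, and let $S'$ be the configuration that the
strict algorithm would move to if given this request. The coin for request $t$ is
independent of $(S,S')$, so this request contributes $\E\norm{S-S'}/s$ to $\E M$.
By Lemma~\ref{lem:remote}(a), our expected service cost is therefore at most
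$3s\,\E M$. The expected total cost is at most $6s\,\E M$.

Now fix an optimal offline solution, which does not depend on our random choices.
Suppose it serves request $t$ with the graph $W_t$, and that its copy operations
have total $d_T$-length $L$. We get a solution of the strict problem by following
its configurations, and making the detour of Lemma~\ref{lem:remote}(b) and back at
each sampled request. By Lemma~\ref{lem:copy}(b), this solution moves by at most
\[
  2L+4\sum_{t\text{ sampled}}d_T(W_t)
\]
plus an additive constant. In expectation over $T$ and the sample, the displayed
quantity is at most $4\kappa\cdot\mathrm{OPT}/s$. Apply Theorem~\ref{thm:strict}
conditionally on $T$ and the sample. Our competitive ratio is at most $24\kappa$
times the ratio in that theorem, which gives all three results.
\end{proof}

\appendix

\section{Proofs from Section~\ref{sec:hst}}\label{app:omitted}

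\subsection{Omitted Proofs from Section~\ref{sec:props}}\label{app:props}

\begin{proof}[Proof of Claim~\ref{clm:box}]
We use induction on $t$. Suppose $a^t_e>1$, and choose such an atom $e$ of
smallest level. This coordinate has increased, so $\alpha_e>0$ by \eqref{eq:kkt}.
Hence some tight constraint has $e$ on its left side. It is not $a_e\ge0$ or
$a_e\ge1$, so it has the form \eqref{eq:k1} or \eqref{eq:k2}.

Remove $e$ from $U$, or remove its file from $G$. The left side falls by more than
$1$. Removing an atom from $U$ lowers $\rho(U)$ by $0$ or $1$. So in \eqref{eq:k2}
the right side falls by at most $1$. In \eqref{eq:k1} it loses at most one term
$a^t_{u,j}$. This term is either the constant $1$ or an atom of smaller level than
$e$, so it is at most $1$. In both cases $a^t$ violates the new constraint, which
contradicts $a^t\in K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:fill}]
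Let $a\in K\cap[0,1]^E$, and let $U$ attain the maximum in \eqref{eq:max} for a
node $u$. Constraint \eqref{eq:k2} with $G=\F$ gives $\Lambda_u\le k_u-|x_u|$. If
$u$ is light, \eqref{eq:k1} gives
$\Lambda_u\le\sum_{j\le\rho(U)}(1-a_{u,j})\le\zeta_u$.

Set $z_\rt:=k_\rt-F$. For a node $u$ with heavy child $h$ and light children $c$,
define
\[
  z_c:=\min\big(\zeta_c,\;k_c-|x_c|\big),\qquad
  z_h:=\min\Big(z_u-\dup_u(x)-\sum_{c\ne h}\zeta_c,\;k_h-|x_h|\Big).
\]
Constraints \eqref{eq:p1} and \eqref{eq:p2} hold by construction. Moreover,
$z_u\ge\Lambda_u\ge0$ for all $u$. For the root and the light nodes, this follows
from the two bounds above. For heavy nodes, it follows from the first bound and
\eqref{eq:load}, by induction from the root. So $(x,z)$ is a plan.

Now let $a$ change, and let $\mu_u$ be the total absolute change of the atoms of
the children of $u$. The definitions give
$\sum_{c\in\ch(u)}|\Delta z_c|\le|\Delta z_u|+2\mu_u$. Multiplying by the weight
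of the children and summing,
\[
  \sum_{u\ne\rt}w_u|\Delta z_u|\le\frac1{10}\sum_{u\ne\rt}w_u|\Delta z_u|
  +2\norm{\Delta a}_w.
\]
Hence $\norm{\Delta(x,z)}\le4\norm{\Delta a}_w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:repair}]
Note that $\delta\le1/4$. Let $\theta$ be $0$ on $[0,\frac12]$, equal to $1$ on
$[1-\delta,1]$, and linear in between. It is $4$-Lipschitz, and
$\theta(t)\le t+\delta$. Set $x'_{u,f}:=\theta(x_{u,f})$. Only entries above
$\frac12$ can grow, so $|x'_u|\le|x_u|+2\delta k_u$.

Fix an internal node $u$ and a file $f$, and let $q$ be the number of children
with $x_{c,f}>\frac12$. If $q\le1$, then $f$ contributes nothing to $\dup_u(x')$.
If $q\ge2$, then at least $q/2$ of these children are light, so
$q\le4\sum_{c\text{ light}}x_{c,f}$. The contribution of $f$ grows by at most
$\delta q$. Summing over $f$, and using $|x_c|\le k_c$,
\[
  \dup_u(x')\le\dup_u(x)+4\delta\sum_{c\in\ch(u)\text{ light}}k_c.
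\]
Let $z'_u:=z_u+4\delta\sum_ck_c$, where the sum is over all light proper
descendants $c$ of $u$. The added term does not depend on the plan, and $(x',z')$
satisfies \eqref{eq:p2}. Each leaf is counted at most $\ell-1$ times in this sum,
so
\begin{equation}\label{eq:over}
  z'_u+|x'_u|\le k_u+4\delta(\ell-1)k_u+2\delta k_u\le(1+\eps)k_u.
\end{equation}
Thus \eqref{eq:p1} holds for the enlarged capacities. Raising $z'_\rt$ to its
prescribed value preserves both constraints, and proves the first statement.

For $\eps=1/(2m)$, the right side of \eqref{eq:over} is at most $k_u+\frac12$. We
remove this excess from $(x',z')$, taken before $z'_\rt$ is raised, with the
function
\[
  \sigma(t):=\lfloor t\rfloor+\big(2(t-\lfloor t\rfloor)-1\big)^+.
\]
It is non-decreasing and $2$-Lipschitz, with $\sigma(t+1)=\sigma(t)+1$ and
$\sigma(j)=\sigma(j+\frac12)=j$ for integers $j$. It is also superadditive. To see
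this, it suffices to consider $t,t'\in[0,1)$. If one of them is at most $\frac12$,
use monotonicity. Otherwise, $\sigma(t)+\sigma(t')=2(t+t')-2\le\sigma(t+t')$.

Apply $\sigma$ to every entry of $(x',z')$. By superadditivity,
\[
  \sigma(z'_u)+\sum_f\sigma(x'_{u,f})\le\sigma(k_u+\tfrac12)=k_u,
\]
which is \eqref{eq:p1}. With $\pi_f:=(\sum_cx'_{c,f}-1)^+$, we have
$\sum_c\sigma(x'_{c,f})\le\sigma(1+\pi_f)=1+\sigma(\pi_f)$. Therefore
\[
  \dup_u(\sigma(x'))+\sum_c\sigma(z'_c)\le\sum_f\sigma(\pi_f)+\sum_c\sigma(z'_c)
  \le\sigma(z'_u),
\]
which is \eqref{eq:p2}. The root entry becomes $\sigma(z'_\rt)=k_\rt-F$, as
required. Both maps send values $x_{u,f}\ge1-\delta$ to $1$, and the value $0$ to
$0$.
\end{proof}

\subsection{Miscellaneous Lemmas}

\begin{lemma}[Copy Costs]\label{lem:copy}
Measure the lengths of copy operations in $d_T$.
\begin{enumerate}
\item[(a)] Let $(H_u)$ and $(H'_u)$ be families of sets of files, indexed by the
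  nodes. Suppose that in each family the root has the set $\F$, and the set of an
  internal node is contained in the union of the sets of its children. Suppose
  also that $H'_u\setminus H_u\subseteq H'_{p(u)}$ for all $u\ne\rt$. Then the
  memory contents $(H_v)_{v\in V}$ can be turned into $(H'_v)_{v\in V}$ by
  deletions and by copy operations of total length at most
  $3\sum_{u\ne\rt}w_u|H'_u\setminus H_u|$. In particular, any configuration $S$
  can be turned into any $S'$ with length at most $3\norm{S-S'}$.
\item[(b)] If configurations $S^0,S^1,\dots$ are produced by deletions and by copy
  operations of total length $L$, then
  $\sum_t\norm{S^t-S^{t-1}}\le2L+F\sum_{u\ne\rt}w_u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix a file $f$. For each node $u$ with $f\in H_u\cup H'_u$, choose a
representative leaf in $L_u$. It is an old holder of $f$ if $f\in H_u$, and a new
holder otherwise. Process the nodes with $f\in H'_u\setminus H_u$ from the root
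down, and copy $f$ from the representative of $p(u)$ to that of $u$. The source is
defined because $f\in H'_{p(u)}$. It holds $f$, either from the start or by an
earlier copy. The length is at most $2w_u(1+\frac1{10}+\cdots)\le3w_u$. Every leaf
that needs a new copy is its own representative, and so receives one. Finally,
delete the copies that are no longer wanted.

(b) A copy from $v$ to $v'$ enlarges $S_u$ only if $L_u$ contains $v'$ but not $v$.
These nodes have total weight at most $d_T(v,v')$. At each node, the number of
removals exceeds the number of additions by at most $F$.
\end{proof}

\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

Bubeck, Coester, and Rabani~\cite{BCR23} construct $n$-point metrics on which
every randomized algorithm for the $(n-1)$-server problem has ratio
$\Omega(\log^2n)$. In that problem the state is the one point without a server,
called the \emph{hole}, which must avoid each request. We show that a
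$c$-competitive algorithm $\mathcal A$ for distributed paging gives a
$4c$-competitive algorithm for moving the hole.

Give every processor capacity $1$. Start with a file $g$ at the hole, and a file
$f$ everywhere else. Let $d_{\min}$ and $d_{\max}$ be the smallest and largest
distances between distinct points. Replace each server request $v$ by a block of
$\lceil2s\,d_{\max}/d_{\min}\rceil$ reads of $f$ at $v$. An offline solution can
keep $g$ at the optimal hole and $f$ everywhere else, using one exchange for each
move. So the paging optimum is at most $2s$ times the server optimum.

Now run $\mathcal A$. The copies of $g$ that it creates form a rooted tree, in
which each copy is a child of the copy it was made from. The length of an edge is
the distance of that copy operation. Keep the hole at a surviving copy of $g$.
When this copy is deleted, climb to the lowest node whose subtree contains a
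surviving copy, and descend to such a copy. The hole leaves a subtree only when no
copy in it survives, and no new copy can appear there later. So it crosses each
edge at most twice, and these moves cost at most $2/s$ times the reconfiguration
cost of $\mathcal A$.

Consider the block for a request $v$. If $v$ holds $f$ at one of its reads, then
the hole is not at $v$ at that moment, and the server request is served. Otherwise
$\mathcal A$ pays at least $2s\,d_{\max}$ for the reads in the block. In that case,
if the hole is at $v$, we move it to another point and back, at cost at most
$2d_{\max}$. In total, the hole moves by at most $2/s$ times the cost of
$\mathcal A$. In expectation, this is at most $4c$ times the server optimum plus an
additive constant. \qed

\end{document}
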